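# Sampling Is Storing: A Coding Theorem for Static Data Structures

Claude

*Autonomous unpublished manuscript*

## Abstract

Suppose that a query algorithm, run on an arbitrarily long *uniformly random* memory, answers all queries about any given input correctly with probability at least $2^{-s}$. We show that the input can then be stored in essentially $s$ bits with few probes. If the structure is stored together with an unrelated array of $\varepsilon s$ bits, the number of probes grows by only a constant factor and, with public coins, the redundancy is $O(1)$ bits. Without an array we obtain an essentially optimal trade-off. This determines, for every static problem, the power of the augmentation that Hu, Kuszmaul, Liang, Yu, Zhang and Zhou studied for retrieval.

As consequences, we obtain deterministic cell-probe structures with $O(1)$ probes and only $O(1)$ words of redundancy for minimal perfect hashing, dictionaries, and entropy-coded Markov sources. None of these needs an external array. We also match Viola's bit-probe lower bound for membership, and settle the retrieval trade-off for arbitrary value ranges.

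## 1. Results

### 1.1 Model

Logarithms are base 2. A *static problem* has a finite set $\mathcal X$ of inputs, a set of queries, and for each input a set of correct answer vectors. We use the cell-probe model with $w$-bit words, and all probe bounds are worst-case. *Redundancy* is space beyond the information-theoretic optimum.

In a *public-coin* structure, the encoder and the query algorithm share free randomness, as in [HKL+25]. For each input, the encoder succeeds with probability at least $1/2$ and otherwise reports failure. When it succeeds, all queries are answered correctly.

A *$t$-probe sampler of cost $s$* is a query algorithm that adaptively reads at most $t$ symbols of a string $r\in[V]^N$, and has the following property. For every input, a uniformly random $r$ makes the whole answer vector correct with probability at least $2^{-s}$. The length $N$ is unrestricted.

An $s$-bit deterministic structure is a sampler of cost $s$. This observation of Viola [Vio12a] is a standard route to data-structure lower bounds; see, for example, [AGM+25]. We prove a converse.

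### 1.2 The main theorem

**Theorem 1 (local coding theorem).** Let $V\ge2$, $v=\log V$, $s\ge2$ and $w=\Omega(\log s)$, and let $N$ be arbitrary. Consider the following task: given any set $R\subseteq[V]^N$ of density at least $2^{-s}$, select some $r\in R$ and store it so that query $c$ returns $r_c$. The query algorithm does not know $R$.

**(a)** For every $\ell\ge5$ there is a public-coin structure with $s+4s\,2^{-\ell}+O(1)$ bits and $O(1+\ell v/w)$ probes.

**(b)** Let $\varepsilon>0$ be constant, $v=O(w)$ and $m\ge\varepsilon s$. There is a public-coin structure that also stores an arbitrary $m$-bit array and uses $s+m+O(1)$ bits in total. Any symbol of $r$, and any word of the array, can be read with $O(1)$ probes.

Taking $R$ to be the set of strings on which a sampler is correct gives the following equivalence.

**Corollary 2.** Consider any static problem. Let $s\ge2$ and $w=\Omega(\log(s+m+\log|\mathcal X|))$, and let samplers have $w$-bit symbols.

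1. Suppose a deterministic $t$-probe structure stores the input and an $m$-bit array in $s+m$ bits. Then there is a $t$-probe sampler of cost $s$.
2. Suppose there is a $t$-probe sampler of cost $s$, and $m=\Omega(s)$. Then a deterministic $O(t)$-probe structure stores the input and an $m$-bit array in $s+m+O(w)$ bits.
3. With no array, such a sampler gives a deterministic structure with $s+O(w)$ bits and $O(t\log s)$ probes.

Open Problem 4 of [HKL+25] asks which problems other than retrieval benefit from an augmented array. Corollary 2 answers this for all static problems: augmented space equals sampling cost, up to $O(1)$ words and a constant factor in probes.

Retrieval is the special case of Theorem 1 in which $R$ is a subcube. The lower bounds of [HKL+25, Theorems 2.1 and 2.5] therefore apply. They show that the trade-off in (a) is optimal up to a factor $v$ in the redundancy and the constant in the exponent. They also show that (b) fails for $m=o(s)$ when $v=\Theta(w)$.

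### 1.3 Applications and previous bounds

In the applications $n$ is large, $w=\Theta(\log n)$, and all universes and value ranges have size at most $\mathrm{poly}(n)$.

**Minimal perfect hashing.** The task is to store a function that maps a given $n$-set $S\subseteq[U]$ bijectively to $[n]$. For $U\ge n^2$ this needs $\log(n^n/n!)-O(1)$ bits, even with public coins, because one function serves at most $(U/n)^n$ sets.

The best constant-time redundancy we know of is $O(n(\log\log n)^2/\log n)$, due to Hagerup and Tholey [HT01]. Lehmann, Sanders, Walzer and Ziegler [LSWZ25] obtain redundancy $O(\epsilon n)$ with expected query time $O(\log(1/\epsilon))$, for $\epsilon\ge n^{-3/7}$.

**Theorem 3.** Minimal perfect hashing is possible with $O(1)$ probes and $\log(n^n/n!)+O(1)$ bits using public coins, and with $\log(n^n/n!)+O(\log n)$ bits deterministically. On a standard word RAM, $n\log e+O(\sqrt n\log^2n)$ bits suffice for $O(1)$ query time, with all hash functions counted in the space.

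**Dictionaries.** The task is to store $n$ keys from $[U]$, where $U\ge2n$, with values in $[\sigma]$. The optimum is $\mathrm{OPT}=\log\binom Un+n\log\sigma$. Following [Pag01, Păt08, Yu20], the best known redundancy with $O(1)$ worst-case probes is $\operatorname{polylog}n$, due to Hu, Liang, Yu, Zhang and Zhou [HLY+25].

**Theorem 4.** There is a deterministic $O(1)$-probe dictionary with $\mathrm{OPT}+O(\log n)$ bits. With public coins, $\mathrm{OPT}+\frac12\log n+O(1)$ bits suffice. If also $U\ge n^3$, then $\mathrm{OPT}+O(1)$ bits suffice.

**Entropy coding with random access.** Viola, Weinstein and Yu [VWY20] store a random walk within $O(1)$ bits of its pointwise information content, with $O(\log n)$ query time. They ask whether constant time is possible for this benchmark.

**Theorem 5.** Fix an irreducible aperiodic Markov chain $P$ on a finite set of at least two states. A deterministic structure stores every path $x_0,\dots,x_n$ of probability $P(x)=\prod_iP(x_{i-1},x_i)>0$ in $\log(1/P(x))+O(\log n)$ bits, and returns any $x_i$ with $O(1)$ probes.

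**Bit probes.** Viola [Vio12b] proved that storing $n$-subsets of $[3n]$ with $q$ bit probes requires redundancy $n/2^{O(q)}-\log n$. For i.i.d. sources at rate $H+\epsilon$, Mazumdar, Chandar and Wornell [MCW15] achieve $O(\epsilon^{-1}\log\epsilon^{-1})$ bit probes. They prove that $\Omega(\log\epsilon^{-1})$ are necessary for non-dyadic sources. We match both lower bounds.

**Theorem 6.** Fix a distribution $\pi$ whose support is finite and has at least two letters. There are constants $c,q_0>0$ such that the following holds for all $s$ and all $q\ge q_0$. A deterministic structure of $s+O(n2^{-cq}+\log n)$ bits stores any length-$n$ string $x$ with $\prod_i\pi(x_i)\ge2^{-s}$, and returns any $x_i$ with $q$ bit probes.

For membership, take $\pi=\mathrm{Bernoulli}(1/3)$, length $3n$, and $s=\log\binom{3n}{n}+O(\log n)$. For source coding, take $s=n(H+\epsilon/2)$.

**Retrieval.** In [HKL+25] the optimal retrieval trade-off is attained only when the value range $V$ is a power of two. Their augmented retrieval structure has redundancy $O(\log^2n)$ for $V\ge n^3$.

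**Theorem 7.** Let $V\ge2$ be any integer, with $v=\log V\le w$.

1. On a word RAM with free random hash functions, retrieval is possible in $O(t)$ time and $nv+O(n2^{-\Omega(tw/v)}+\log^2n)$ bits.
2. Together with an array of $\varepsilon n$ values, retrieval is possible with $O(1)$ probes. The redundancy is $O(1)$ with public coins and $O(\log n)$ deterministically.

Part 1 resolves Open Problem 1 of [HKL+25]. Part 2 resolves the cell-probe versions of Problems 2 and 3.

### 1.4 Scope and techniques

Our encoders use exhaustive search, so we do not claim efficient construction, which [HT01] and [LSWZ25] do have. The results are in the cell-probe model unless the word RAM is named. In particular, we do not improve the $n^\epsilon$ word-RAM redundancy of [HLY+25].

The code itself is simple: each symbol $r_c$ is a random function of a constant number of random memory blocks. It is a nonlinear relative of the retrieval structures of [DW19, HKL+25]. The difficulty is that different memories decode to correlated strings, and $R$ is arbitrary.

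We control these correlations with a hypercontractive inequality for random erasures, and then apply a truncated second-moment argument. Inequalities of this kind are known for the binary erasure channel [NW16]. We prove the version we need, which handles large alphabets.

## 2. Standard tools

**Repetition.** Suppose a construction succeeds with probability $p$. Take $\lceil p^{-1}\ln(1/\delta)\rceil$ independent copies of the coins, and store the index of a successful copy. Every query first reads this index. The failure probability becomes at most $\delta$.

If $\delta<1/|\mathcal X|$, some fixed choice of coins works for all inputs. So for constant $p$, the structure becomes deterministic at a cost of $\log\log|\mathcal X|+O(1)$ bits. This is Newman's argument [New91].

**Arrays** [DPT10]. An array of $L\le\mathrm{poly}(n)$ elements from an alphabet of size $\Lambda\le\mathrm{poly}(n)$ can be stored in $L\log\Lambda+O(1)$ bits, with $O(1)$ probes per access.

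**Expanders** (see [HLW06]). For every $K$ there are constants $\Delta$ and $\delta_0\in(0,1)$ with the following property. For all large $L$, some bipartite graph on $[L]\times[L]$ has maximum degree at most $\Delta$, and every left set $T$ with $|T|\le\delta_0L$ has at least $K|T|$ neighbours. After increasing $\Delta$ by one, we may assume that all edges $(j,j)$ are present.

## 3. An erasure inequality

Let $\Sigma$ be a finite set, and let $R\subseteq\Sigma^N$ have density $\mu>0$. For $I\subseteq[N]$, define
$$
\varphi(r,I)=\frac{\Pr[r'\in R\mid r'_I=r_I]}{\mu},
$$
where $r'$ is uniform in $\Sigma^N$. This is the factor by which copying $r$ on $I$ raises the chance of landing in $R$. Note that $\varphi(r,\emptyset)=1$ and $\mu\varphi\le1$.

Fix $v\ge1$. Call $(\rho,\theta,\xi)\in(0,1]^3$ *admissible* if
$$
\rho\,2^{v\theta(1-\xi)}\le\xi^2 .
$$

**Definition.** The set $R$ is *$v$-diffuse* if, for every admissible triple,
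$$
\mathbb E\big[\varphi(r,I)^\theta\big]\le\mu^{-\theta\sqrt\xi}. \tag{1}
$$
Here $r$ is uniform in $R$. The set $I$ is independent of $r$ and contains each coordinate independently with probability $\rho$.

**Lemma 8.** Let $(\rho,\theta,\xi)$ be admissible. If a random variable $g$ satisfies $0\le g\le2^v$ and $\mathbb Eg=1$, then
$$
1-\rho+\rho\,\mathbb Eg^{1+\theta}\le\mathbb Eg^{1+\theta\xi}.
$$

*Proof.* Put $\Phi_a(u)=u^{1+a}-1-(1+a)(u-1)$ and $F=\Phi_{\theta\xi}-\rho\Phi_\theta$. Then $F(1)=F'(1)=0$, and
$$
F''(u)=\theta u^{\theta\xi-1}\big[\xi(1+\theta\xi)-\rho(1+\theta)u^{\theta(1-\xi)}\big].
$$
For $0<u\le2^v$ this is nonnegative, because $1+\theta\xi\ge\xi(1+\theta)$ and $\rho u^{\theta(1-\xi)}\le\xi^2$. Hence $F\ge0$ on $[0,2^v]$. The claim is the inequality $\mathbb EF(g)\ge0$. ∎

**Lemma 9.**

1. If $|\Sigma|\le2^v$, then every nonempty $R\subseteq\Sigma^N$ is $v$-diffuse.
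2. Let $\Sigma$ be arbitrary. Suppose there are $S\subseteq[N]$ and $1\le W\le2^v$ such that $\mu=W^{-|S|}$, and $\varphi(r,I)\le W^{|I\cap S|}$ for all $r\in R$ and all $I$. Then $R$ is $v$-diffuse.

*Proof.* Fix an admissible triple, and put $p=1+\theta\xi$ and $q=1+\theta$.

*Part 1.* Give $\Sigma\cup\{\bot\}$ the measure with mass $1-\rho$ on $\bot$ and mass $\rho$ spread uniformly over $\Sigma$. For $g:\Sigma\to\mathbb R_{\ge0}$, let $Tg$ equal $g$ on $\Sigma$ and $\mathbb Eg$ at $\bot$.

If $\mathbb Eg=1$, then $g\le|\Sigma|\le2^v$ and $\mathbb Eg^p\ge1$. Lemma 8 gives
$$
\|Tg\|_q^q\le\mathbb Eg^p\le(\mathbb Eg^p)^{q/p}.
$$
By homogeneity, $\|Tg\|_q\le\|g\|_p$ for all $g\ge0$.

This inequality tensorizes in the usual way. Write $T^{\otimes N}=T\otimes T'$. Let $x_1,y_1$ be the input and output variables of $T$, and let $y'$ be the output variable of $T'$. For $f\ge0$,
$$
\|T^{\otimes N}f\|_q
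\le\big\|\,\|T'f\|_{L^p(x_1)}\big\|_{L^q(y')}
\le\big\|\,\|T'f\|_{L^q(y')}\big\|_{L^p(x_1)}
\le\|f\|_p .
$$
The three steps use the one-coordinate bound, Minkowski's inequality for $p\le q$, and induction on $N$.

Take $f=\mathbf 1_R/\mu$, so that $\varphi(r,I)=\mathbb E[f\mid r_I]$. The left side of (1) then equals the expectation of $f\varphi^\theta$, and hence of $\varphi^{1+\theta}$, for $r$ uniform in $\Sigma^N$. It is therefore
$$
\|T^{\otimes N}f\|_q^q\le\|f\|_p^q=\mu^{-\theta\xi(1+\theta)/(1+\theta\xi)}.
$$
Finally, $\xi(1+\theta)/(1+\theta\xi)\le2\xi/(1+\xi)\le\sqrt\xi$.

*Part 2.* Apply Lemma 8 to the variable that equals $W$ with probability $1/W$ and is $0$ otherwise. This gives
$$
\mathbb E\varphi^\theta\le(1-\rho+\rho W^\theta)^{|S|}\le W^{\theta\xi|S|}\le\mu^{-\theta\sqrt\xi}. \qquad∎
$$

## 4. Proof of the coding theorem

We prove a slightly more general statement, which is needed for perfect hashing.

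**Proposition 10.** Let $\Sigma$ be any finite alphabet and let $v\ge1$. Both parts of Theorem 1 hold, with this $v$, for the class of $v$-diffuse sets $R\subseteq\Sigma^N$ of density $\mu\in[2^{-s},2^{1-s}]$.

To deduce Theorem 1, add dummy coordinates until $V^N\ge2^s$. The encoder replaces $R$ by a subset of size $\lceil2^{-s}V^N\rceil$, which is $(\log V)$-diffuse by Lemma 9.

### 4.1 The code

Choose an integer block length
$$
\beta\ge\max\{v,\ 16\log(2es)\},
$$
and put $Q=2^\beta$. Below, $\beta$ and the number of blocks $M$ are chosen so that
$$
M\le2s,\qquad s\le2M\beta. \tag{2}
$$
In particular,
$$
Q\ge(eM)^{16},\qquad(1+Q^{-1/4})^M\le2. \tag{3}
$$

The memory is a string $z\in[Q]^M$. Let $k$ be a large constant. Independently for each $c\in[N]$, the public coins provide:

- a tuple $\Gamma(c)$ of $k$ independent uniform addresses in $[M]$;
- a random function $H_c:[Q]^k\to\Sigma$ whose values are uniform and pairwise independent.

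The decoded string $r(z)$ is given by
$$
r_c(z)=H_c(z_{\Gamma(c)}).
$$
Reading one symbol takes $O(1+\beta/w)$ probes.

**Small $s$.** If $s\le C\beta$ for a constant $C$, we instead use a single block $z$ of $\lceil s\rceil$ bits and put $r_c(z)=H_c(z)$. The strings $r(z)$ are pairwise independent, and the expected number of them in $R$ is at least 1. By the second-moment inequality, one of them lies in $R$ with probability at least $1/2$. Any array is stored verbatim. We may therefore assume that $s/\beta$ exceeds a sufficiently large constant.

**Pairs of memories.** For $A\subseteq[M]$, let $I(A)$ be the set of $c$ whose addresses all lie in $A$. It contains each coordinate independently with probability $(|A|/M)^k$.

Suppose $z$ and $z'$ agree exactly on the blocks in $A$. Given $\Gamma$ and $r(z)$, the string $r(z')$ copies $r(z)$ on $I(A)$ and is uniform elsewhere. Thus
$$
\Pr[r(z')\in R\mid\Gamma,\ r(z)=r]=\mu\,\varphi(r,I(A)). \tag{4}
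$$
For each $z$ and $A$ there are at most $Q^{M-|A|}$ such memories $z'$.

**Lemma 11.** Fix $\delta\in(0,1)$, and let $k$ be large enough in terms of $\delta$. Let $r$ be uniform in $R$ and independent of $\Gamma$. With probability at least $0.9$,
$$
\varphi(r,I(A))\le Q^{|A|/2}\quad\text{for all }A\text{ with }|A|\le(1-\delta)M. \tag{5}
$$

*Proof.* The case $A=\emptyset$ is trivial. Let $|A|=a\ge1$ and $\alpha=a/M\le1-\delta$. Put $\rho=\alpha^k$ and $\xi=(\alpha/8)^2$, and define $\theta$ by $Q^\theta=(e/\alpha)^{16}$. By (3), $\theta\le1$.

Since $v\le\beta$,
$$
\rho\,2^{v\theta}\le\alpha^k(e/\alpha)^{16}\le(\alpha/8)^4=\xi^2,
$$
provided $(1-\delta)^{k-20}\le e^{-16}8^{-4}$. So the triple is admissible.

By (1) and (2), $\mathbb E\varphi^\theta\le2^{s\theta\alpha/8}\le Q^{\theta a/4}$. Markov's inequality gives
$$
\Pr[\varphi>Q^{a/2}]\le Q^{-\theta a/4}=(\alpha/e)^{4a}.
$$
There are at most $(e/\alpha)^a$ sets of size $a$. The total failure probability is therefore at most $\sum_{a\ge1}e^{-3a}<0.1$. ∎

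**Truncated second moment.** Call $z$ a *solution* if $r(z)\in R$. In part (b), a solution must also pass some checks, whose randomness is independent of $\Gamma$ and the $H_c$. Let $\lambda$ be the expected number of solutions.

We will declare certain pairs $(r,\Gamma)$ *good*, so that two conditions hold for some $Z\ge1$.

- For $r$ uniform in $R$, the pair is good with probability at least $0.8$.
- For every good pair $(r,\Gamma)$ and every $z$, condition on $\Gamma$ and on $z$ being a solution with $r(z)=r$. Then the expected number of solutions is at most $2(Z+\lambda)$.

Let $X$ count the solutions $z$ for which $(r(z),\Gamma)$ is good. For fixed $z$, the string $r(z)$ is uniform and independent of $\Gamma$, so $\mathbb EX\ge0.8\lambda$. The second condition gives $\mathbb EX^2\le2(Z+\lambda)\,\mathbb EX$. Hence
$$
\Pr[\text{a solution exists}]\ge\frac{(\mathbb EX)^2}{\mathbb EX^2}\ge0.2\min\{1,\lambda/Z\}. \tag{6}
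$$

### 4.2 Part (a)

Set
$$
\beta=\lceil\max\{\ell v,\ 16\log(2es)\}\rceil,\qquad
\beta'=\beta-15v2^{-\ell},\qquad
M=\lfloor s/\beta'\rfloor .
$$
Since $\ell\ge5$, we have $\beta'\ge0.9\beta$. Hence (2) holds, and $\log(1/\mu)\ge s-1\ge M\beta/2$. The expected number of solutions is $\lambda=Q^M\mu$. Take $\delta=1/8$ and $k\ge36$.

By (4), the conditional expected number of solutions is at most
$$
\sum_{A\subseteq[M]}Q^{M-|A|}\mu\,\varphi(r,I(A)). \tag{7}
$$
The term $A=[M]$ equals 1. If (5) holds, the terms with $|A|\le7M/8$ sum to at most $\lambda(1+Q^{-1/2})^M\le2\lambda$. Let $Y$ be the sum of the remaining terms.

Consider one remaining term. Put $d=M-|A|$, so that $1\le d<M/8$, and let
$$
\rho=(1-d/M)^k,\qquad\theta=1/v,\qquad\xi=\rho^{1/3}.
$$
This triple is admissible because $\xi2^{1-\xi}\le1$ on $[0,1]$.

The function $1-(1-u)^{k/6}$ is concave, vanishes at $0$, and is at least $1/2$ at $u=1/8$. Hence $1-\sqrt\xi\ge4d/M$. By (1),
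$$
\mathbb E\big[(Q^d\mu\varphi)^\theta\big]
\le Q^{\theta d}\mu^{4\theta d/M}
\le Q^{-\theta d}
\le2^{-\ell d}.
$$
Put $\eta=M2^{-\ell}$. Since $u\mapsto u^\theta$ is subadditive,
$$
\mathbb EY^\theta\le\sum_{d\ge1}\binom Md2^{-\ell d}\le e^\eta-1 .
$$
So with probability at least $0.9$ we have $Y^\theta\le10(e^\eta-1)\le e^{10\eta}$. In that case $Y\le Z:=2^{15\eta v}$.

Call $(r,\Gamma)$ good if (5) holds and $Y\le Z$. This has probability at least $0.8$, and it bounds (7) by $1+Z+2\lambda\le2(Z+\lambda)$.

Let $h=s-M\beta'\in[0,\beta)$. Then $\lambda/Z\ge2^{-h}$, so by (6) a solution exists with probability at least $0.2\cdot2^{-h}$. Use $\lceil5\cdot2^h\rceil$ independent copies of the code. With probability at least $1-1/e$ one of them has a solution, and we store its index and the solution.

The index has $O(\beta)$ bits, so a query makes $O(1+\beta/w)=O(1+\ell v/w)$ probes. The space is
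$$
M\beta+h+O(1)=s+15Mv2^{-\ell}+O(1)\le s+4s2^{-\ell}+O(1),
$$
because $Mv\le s/(0.9\ell)$. ∎

**Remark 12.** The same proof works for any larger $\beta$. It also works with $M=\lceil s/\beta'\rceil$. In that case $\lambda\ge Z$, so a single copy succeeds with probability at least $0.2$, at a cost of at most $\beta$ extra bits. We use this version on the word RAM.

### 4.3 Part (b)

We may assume $\varepsilon\le1/4$. Set
$$
\beta=\lceil\max\{v,\ 16\log(2es)\}\rceil=O(w),\qquad
M_0=\lfloor s/\beta\rfloor,\qquad
L=\lfloor\varepsilon M_0\rfloor,\qquad
M=M_0+L .
$$
Then (2) holds. View the first $L\beta\le m$ bits of the array as $a_1,\dots,a_L\in[Q]$, and store the rest verbatim.

Partition the $M$ blocks into $L$ groups, each of size between $4$ and $\kappa=\lceil3/\varepsilon\rceil$. Take the expander of Section 2 with $K=2\kappa$. Its left vertices are the groups, and its right vertices are $L$ *checks*.

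Check $j$ applies an independent random function $G_j$, with range $[Q]$, to the blocks in its adjacent groups. It passes if the result is $a_j$. A solution must pass all checks, so each $a_j$ can be read from a solution with $O(1)$ probes. Now $\lambda=Q^{M-L}\mu$.

Put $\delta=\delta_0/\kappa$, and call $(r,\Gamma)$ good if (5) holds. For $A\subseteq[M]$, write $D=[M]\setminus A$, and let $\nu(D)$ be the number of checks that read a block of $D$. A memory that differs from a solution exactly on $D$ passes all checks with probability $Q^{-\nu(D)}$. So the conditional expected number of solutions is at most
$$
\sum_{A\subseteq[M]}Q^{|D|-\nu(D)}\mu\,\varphi(r,I(A)).
$$

*Terms with $|D|\le\delta M$.* Here $|D|\le\delta_0L$, and $D$ meets between $|D|/\kappa$ and $|D|$ groups. Expansion gives $\nu(D)\ge2|D|$. Since $\mu\varphi\le1$, these terms sum to at most $(1+1/Q)^M\le2$.

*Terms with $|D|>\delta M$.* If check $j$ reads no block of $D$, then group $j$ lies inside $A$. Hence $\nu(D)\ge L-|A|/4$. By (5), the term is at most $\lambda Q^{-|A|/4}$. By (3), these terms sum to at most $2\lambda$.

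So (6) applies with $Z=1$. Let $h=s-M_0\beta\in[0,\beta)$, so that $\lambda\ge2^{-h}$. As before, use $\lceil5\cdot2^h\rceil$ copies. The total space is
$$
M\beta+h+O(1)+(m-L\beta)=s+m+O(1).
$$
This proves Proposition 10 and Theorem 1. ∎

### 4.4 Proof of Corollary 2

For part 1, fix an input. The $2^m$ possible arrays have distinct encodings, and each of these answers all queries about the input correctly. A uniformly random memory is therefore correct with probability at least $2^m/2^{s+m}$.

For parts 2 and 3, let $R$ be the set of strings on which the sampler is correct for the given input. Store a member of $R$ using Theorem 1(b), or using Theorem 1(a) with $\ell=5+\log s$. Answer queries by running the sampler on that member, and remove the coins by repetition. ∎

## 5. Applications

Each application has $2^{\mathrm{poly}(n)}$ inputs. By repetition, any constant success probability can be raised to $1/2$ with $O(1)$ extra bits, and the coins can be removed with $O(\log n)$ extra bits.

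We also use the following observation.

**Rounding.** Suppose a sampler uses $J\le\mathrm{poly}(n)$ independent variables with arbitrary distributions, each with at most $\Lambda\le\mathrm{poly}(n)$ outcomes. Put $V=2J\Lambda$. Generate each variable from a uniform symbol of $[V]$, allotting at least $\lceil(V-\Lambda)p\rceil$ symbols to each outcome of probability $p$. Then every event keeps at least a fraction $(1-\Lambda/V)^J\ge1/2$ of its probability.

### 5.1 Minimal perfect hashing (Theorem 3)

Let $R\subseteq[n]^U$ be the set of functions that are injective on $S$. Its density is $\mu=n!/n^n=W^{-n}$, where $1\le W\le e$. For $r\in R$ and $j=|I\cap S|$,
$$
\varphi(r,I)=\frac{(n-j)!/n^{n-j}}{n!/n^n}=\prod_{i=0}^{j-1}\frac1{1-i/n}\le W^j.
$$
The inequality holds because these are the $j$ smallest of $n$ factors whose product is $W^n$.

By Lemma 9(2), $R$ is $2$-diffuse, even though its alphabet is large. Apply Proposition 10(a) with $v=2$, $s=\log(n^n/n!)$ and $\ell=5+\log s$. This gives $s+O(1)$ bits and $O(1)$ probes. Repetition gives the deterministic bound.

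**Word RAM.** We use the splitting trick [DR09]. By the fourth-moment bound, some function from a 4-wise independent family splits $S$ into $\lceil\sqrt n\rceil$ buckets of sizes $n_i\in[\sqrt n/2,\,2\sqrt n]$. We encode each bucket using Remark 12, with a common $\beta=O(\log n)$.

Take $\Sigma=\mathbb F_p$ for a prime $p$ with $\max\{2^\beta,n^2\}\le p\le\mathrm{poly}(n)$. Let each $H_c$ be a random affine function over $\mathbb F_p$. The position of a key within its bucket is its symbol modulo $n_i$.

Let $R$ require that the symbols of the bucket's keys are below $n_i\lfloor p/n_i\rfloor$ and have distinct residues. The calculation above applies with $W$ multiplied by $p/(n_i\lfloor p/n_i\rfloor)=1+O(n_i/p)$. So $R$ is still $2$-diffuse, and the bucket takes $n_i\log e+O(\log n)$ bits.

The coins $(\Gamma(c),H_c)$ of one key can be generated from $O(1)$ random words with statistical error at most $1/n$. Only the coins of the bucket's own keys matter. Pagh and Pagh [PP08] give a hash function that takes $O(\sqrt n)$ words, is evaluated in $O(1)$ time, and with probability $1-o(1)$ is fully random on any fixed set of $2\sqrt n$ keys. With such a function, each bucket succeeds with probability at least $0.1$.

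Hence some list of $O(\log n)$ such functions contains a successful one for every bucket. We store this list, which takes $O(\sqrt n\log^2n)$ bits. For each bucket we also store its size, output offset, memory address, number of blocks and function index, which takes $O(\sqrt n\log n)$ bits in total. Queries take $O(1)$ time. ∎

### 5.2 Dictionaries (Theorem 4)

As in [HLY+25], part of the dictionary's own data will serve as the array.

Let $p=n/U\le1/2$. In the *product model*, each key is present independently with probability $p$ and has a uniform value. Every input with $n$ keys has probability
$$
\omega=p^n(1-p)^{U-n}\sigma^{-n}.
$$
Since $\Pr[\mathrm{Bin}(U,p)=n]=\Theta(n^{-1/2})$,
$$
\log(1/\omega)=\mathrm{OPT}+\tfrac12\log n+O(1).
$$

**The array.** Apply a public random permutation to $[U]$, so that the key set becomes a uniformly random $n$-set. Cut $[U]$ into *groups* of $g=\lfloor1/p\rfloor\ge2$ consecutive elements. Bundle the groups into *buckets* of $B=12\lceil12\ln n\rceil$ groups each. Fewer than $Bg$ elements are left over.

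Call a group a *singleton* if it contains exactly one key. In the product model this has probability $gp(1-p)^{g-1}\ge1/(2e)>1/6$. By Chernoff's bound, a bucket has fewer than $B/12$ singletons with probability at most $e^{-B/48}\le n^{-3}$. Conditioning on there being exactly $n$ keys multiplies probabilities by $O(\sqrt n)$. So with probability $1-o(1)$, every bucket has at least $B/12$ singletons.

For each of the first $B/12$ singletons of each bucket, write down the key's offset within its group, together with its value. This gives an array of a fixed length $L=\Theta(n)$, with $L\le n/6$, over an alphabet of size $g\sigma$. Encode it by [DPT10] in $m=L\log(g\sigma)+O(1)$ bits.

**The sampler.** The product model is generated by the following independent variables, each with $\mathrm{poly}(n)$ outcomes.

1. For each bucket: the $B$-bit pattern saying which of its groups are singletons.
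2. For each group: a uniform pair (offset, value), used if the group is a singleton.
3. For each group: either "empty" or the positions of its two smallest keys. This is distributed conditionally on the group not being a singleton, and is used in that case.
4. For each element of $[U]$: a Bernoulli$(p)$ bit and a uniform value. The bit decides membership for leftover elements, and for elements after the second smallest key of a non-singleton group. The value is used for keys outside singleton groups.

A query reads at most four variables.

Now modify the sampler so that the first $B/12$ singletons of each bucket take their pair from the array. The pattern tells a query which array entry to read. The event that the sampler produces our input constrains each variable separately, and we have removed $L$ constraints of probability $1/(g\sigma)$ each. So this event now has probability $\omega(g\sigma)^L$.

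After rounding, the set $R$ of successful strings has density at least $2^{-s}$, where
$$
s=\log(1/\omega)-L\log(g\sigma)+1=\Theta(n\log(g\sigma))=O(m).
$$
Theorem 1(b) stores the array and a member of $R$ in $\log(1/\omega)+O(1)$ bits, with $O(1)$ probes per query. This proves the public-coin bound for all $U$, and repetition gives the deterministic bound.

**The case $U\ge n^3$.** Here we combine perfect hashing with Feistel-style quotienting (compare [ANS10]). Put $g=\lceil U/n\rceil\ge n^2$, and write keys as pairs $(a,b)\in\mathbb Z_n\times\mathbb Z_g$. Let $f:\mathbb Z_n\to\mathbb Z_g$ be a public random function, and put $b'=b+f(a)$. With probability at least $1/2$, the $n$ keys have distinct values of $b'$.

In that case, let $R$ be the set of functions $r:\mathbb Z_g\to\mathbb Z_n$ for which the $n$ numbers $a+r(b')$ are distinct. This is a coordinatewise translate of the set in Section 5.1. So a member of $R$ can be stored in $\log(n^n/n!)+O(1)$ bits with $O(1)$ probes.

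Store each key's $b'$ and value at position $a+r(b')$ of an array, encoded by [DPT10]. The map $(a,b)\mapsto(a+r(b'),\,b')$ is a bijection. So a query key is present exactly when its position holds its $b'$. The space is
$$
\log\frac{(ng)^n}{n!}+n\log\sigma+O(1)
\le\mathrm{OPT}+n\log\frac{U+n}{U-n}+O(1)
=\mathrm{OPT}+O(1). \qquad∎
$$

### 5.3 Markov sources (Theorem 5)

Let $\pi$ be the stationary distribution. Following [VWY20], cut the path at checkpoints $B=\lceil C\log n\rceil$ steps apart. For a large enough constant $C$, two facts hold:

- $P^B(y,y')\le(1+1/n)\,\pi(y')$ for all states $y,y'$.
- Every $B$-step path has probability at most $n^{-2}$, conditioned on its endpoints.

The first fact is exponential mixing. For the second, some power of $P$ has all its entries in $(0,1)$. So the probability of any single path decays exponentially in its length, while the entries of $P^B$ stay bounded below.

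There are $J=\lfloor n/B\rfloor$ full blocks. Store $x_0$ and the leftover suffix verbatim, in $O(\log n)$ bits.

**The array.** Put $b=\lfloor\log n\rfloor$. Let $h_1,\dots,h_J$ be independent public random functions from $B$-step paths to $\{0,1\}^b$. The array consists of the hashes $a_i=h_i(\text{block }i)$, and has $m=bJ=\Theta(n)$ bits.

Let $\gamma_i$ be the probability that a random $B$-step path, conditioned on having the same endpoints as block $i$, hashes to $a_i$. The $\gamma_i$ are independent, and
$$
\mathbb E\gamma_i\le2^{-b}+n^{-2}\le2^{-b}(1+1/n).
$$
By Markov's inequality, $\prod_i\gamma_i\le4e\,2^{-m}$ with probability at least $3/4$.

**The sampler.** Each checkpoint is drawn independently from $\pi$. For each block, each pair of endpoints and each hash value, there is a further independent variable. It is a path drawn conditionally on those endpoints and that hash value, and is arbitrary if no such path exists. A query reads two checkpoints, one array entry and one path variable.

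Let $P_i$ be the product of the transition probabilities in block $i$. When the bound on $\prod_i\gamma_i$ holds, the sampler produces $x$ with probability
$$
\prod_{i=1}^J\frac{\pi(x_{iB})\,P_i}{P^B(x_{(i-1)B},x_{iB})\,\gamma_i}\ \ge\ \frac{P(x)\,2^m}{4e^2}.
$$
After rounding, we may take an integer $s=\log(1/P(x))-m+O(1)$. It satisfies $s=O(n)=O(m)$. Store $s$ in an $O(\log n)$-bit header, apply Theorem 1(b), and remove the coins. ∎

### 5.4 Bit probes (Theorem 6)

Every string has probability $2^{-\Theta(n)}$, so we may assume $s=\Theta(n)$. Let $d$ be an integer between a large constant and $n^{1/4}$. Cut $x$ into blocks of length $d^2$, and store the remainder verbatim.

Apply Theorem 5 to each block, with word size $\Theta(\log d)$. A block $y$ receives a codeword of at most $\log(1/\pi(y))+O(\log d)$ bits. Any letter of $y$ can be decoded from $O(1)$ words of this codeword.

It remains to place these variable-length codewords in memory. Cut them into *pages* of $d$ bits. There are $T=O(n/d)$ potential pages, indexed by a block and a position within its codeword. Any permitted input uses at most $P_0=s/d+O(n/d^2)$ of them.

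Allocate $P=\lceil(1+1/d)P_0\rceil$ slots of $d$ bits each, and note that $T=O(P)$. Give each potential page a list of $\Delta$ independent uniform slots. The probability that, for some $j\le P_0$, some $j$ pages have all their lists inside some $j$ slots is at most
$$
\sum_{1\le j\le P_0}\binom Tj\binom Pj\Big(\frac jP\Big)^{\Delta j}
\le\sum_{j\ge1}\Big[e^2\,\frac TP\,(1+1/d)^{-(\Delta-2)}\Big]^j .
$$
This is below 1 for some $\Delta=O(d)$. Fix lists for which the event does not occur. By Hall's theorem, any $P_0$ or fewer pages can then be placed in distinct slots from their lists.

For each potential page, store the position in its list of the slot it uses. This takes $O(\log d)$ bits per page. Each word of a codeword meets at most two pages, so a query makes $O(\log d)$ bit probes. The total space is
$$
Pd+O(T\log d)+O(d^2)=s+O\!\left(\frac{n\log d}{d}\right).
$$

Taking $d=2^{\Theta(q)}$ proves the theorem for $q\le C\log n$, where $C$ is any fixed constant. For larger $q$, apply Theorem 5 to the whole string. ∎

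### 5.5 Retrieval (Theorem 7)

The functions $[U]\to[V]$ that agree with the $n$ given key–value pairs form a set $R$ of density $V^{-n}$. So $s=nv$.

Part 2 follows from Theorem 1(b), after the array is encoded by [DPT10].

For part 1, we implement Remark 12 on the word RAM. Let $h$ be a free random hash function, and put
$$
H_c(y)=\sum_jh(c,j,y_j)\bmod V,
$$
where $y_j$ is the $j$-th word of $y$. These values are uniform and pairwise independent, and a query takes $O(1+\ell v/w)$ time.

Let $b=\min\{tw/v,\ C\log n\}$ for a large constant $C$, and let $\ell=b+5$. If $v\le2b+2$, the query time is $O(t)$ and the redundancy is
$$
O(nv2^{-b}+\beta)=O(n2^{-b/2}+\log^2n).
$$

Otherwise, put $a=\lfloor v-b\rfloor$ and $V'=\lceil V/2^a\rceil$. Then $\log V'\le b+2$ and $2^aV'\le V(1+2^{-b})$. Split each value into its $a$ low bits and a high part in $[V']$. The splitting loses $O(n2^{-b})$ bits in total.

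Store the high parts by the previous case. Store the low bits by [HKL+25, Theorem 4.1], which uses $O(t)$ time and $na+O(n2^{-\Omega(tw/a)}+\log^2n)$ bits. Adding the bounds proves part 1. ∎
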